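\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\dd}{\mathfrak d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\sS}{\mathsf S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On the Neumann problem for complex Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
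\maketitle

\begin{abstract}
We solve the Neumann problem for the complex $k$-Hessian equation, $2\le k<n$, on strictly $(k-1)$-pseudoconvex domains in $\C^n$, under a subsolution condition which is also necessary. The main step is a quantitative H\"older estimate for the gradient, valid up to the boundary and uniform as the right-hand side degenerates. The proof also applies to real Hessian equations on strictly $(k-1)$-convex domains, which need not be convex.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subset\C^n$ be a bounded domain with smooth boundary and outer unit normal $\nu$, and let $\chi$ be a smooth field of Hermitian matrices on $\bar\Omega$. To a function $u$ we attach the matrix $\g[u]=\chi+(u_{i\bar j})$. Fix $2\le k<n$. We study the Neumann problem
\begin{equation}\label{main}
\sigma_k(\lambda(\g[u]))=e^b\psi\ \text{ in }\Omega,\qquad u_\nu=\varphi\ \text{ on }\partial\Omega .
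\end{equation}
Here $\lambda$ denotes the eigenvalues and $\sigma_k$ is the $k$-th elementary symmetric function. As on a closed Hermitian manifold, the constant $b$ is one of the unknowns. The equation is elliptic in the cone $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. We always assume that $\Omega$ is \emph{strictly $(k-1)$-pseudoconvex}, meaning that the eigenvalues of the Levi form satisfy
\begin{equation}\label{levi}
(\kappa_1,\dots,\kappa_{n-1})\in\Gamma_{k-1}\quad\text{on }\partial\Omega .
\end{equation}

The corresponding Dirichlet problem is well understood. It was solved by Caffarelli-Nirenberg-Spruck \cite{CNS} in $\R^n$, by Li \cite{Li04} in $\C^n$, and by Collins-Picard \cite{CP} and Yuan \cite{Yuan} on Hermitian manifolds. For closed manifolds see \cite{HMW,DK,Sz}.

The Neumann problem has a different history. Lions-Trudinger-Urbas \cite{LTU} solved it for the real Monge-Amp\`ere equation on uniformly convex domains. Trudinger \cite{Tr} treated real Hessian equations in balls and conjectured solvability on uniformly convex domains. Ma-Qiu \cite{MQ} proved this conjecture for the Robin condition $u_\nu=-u+\varphi$, and Qiu-Xia \cite{QX} for $u_\nu=\varphi+c$. Both proofs use the convexity of the domain; see \cite{JT,GX} for more general real equations under other hypotheses. In complex variables, Li \cite{Li94} solved the Robin problem for the Monge-Amp\`ere equation under a condition linking the Robin coefficient to the principal curvatures. Chen-Wei \cite{CW} considered complex Hessian and Hessian quotient equations. For general $k$ they reduced the second order estimate to the double normal derivative on the boundary, and they obtained existence for $k=n$. See also \cite{DW} for $(n-1)$-plurisubharmonic functions.

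To our knowledge the case $2\le k<n$ has remained open. There are two obstacles. The usual gradient estimate relies on convexity. More seriously, differentiating the equation along $\nu$ produces the pure derivatives $u_{ij}$, about which the equation says nothing. A barrier argument then gives only $|u_{\nu\nu}|\le C\sup|D^2u|$, with a constant which is not small.

We follow the strategy that Yuan \cite{Yuan} used for the Dirichlet problem. Rather than an absolute boundary estimate, he proves one which depends in a scale invariant way on a norm that is not yet controlled. In his barrier, squares of first derivatives are divided by that norm. The boundary estimate is then inserted in a global estimate with the same scaling, and the norm is bounded by rescaling, as in \cite{Chen,DK,Sz}. For the Neumann problem the argument does not close at the level of second derivatives. We show that it does close at every level $C^{1,\alpha}$ with $\alpha<1$, and that this suffices.

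A function $u\in C^2(\bar\Omega)$ is \emph{admissible} if $\lambda(\g[u])\in\Gamma_k$ on $\bar\Omega$. We call $\underline u$ a \emph{subsolution} for the data $\varphi$ if
\begin{equation}\label{sub}
\underline u\ \text{ is admissible}\quad\text{and}\quad \underline u_\nu\le\varphi\ \text{ on }\partial\Omega .
\end{equation}
This condition does not involve $\psi$. Every admissible solution of \eqref{main} satisfies it, so it is necessary for solvability. It is also sufficient.

\begin{theorem}\label{thm-main}
Let $\Omega$ satisfy \eqref{levi}, and let $\varphi\in C^\infty(\partial\Omega)$ have a subsolution. Then for every positive $\psi\in C^\infty(\bar\Omega)$ there are a constant $b$ and an admissible $u\in C^\infty(\bar\Omega)$ solving \eqref{main}. The constant is unique, and $u$ is unique up to an additive constant.
\end{theorem}

\begin{remark}\label{rem-pos}
If $\chi=0$, every positive $\varphi$ has a subsolution, namely a small multiple of the function $\rho$ in Lemma \ref{lem-rho}. So \eqref{main} is solvable for all positive smooth $\varphi$ and $\psi$.
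\end{remark}

The theorem rests on the following estimate. We write $[\,\cdot\,]_\alpha$ for the H\"older seminorm on $\bar\Omega$.

\begin{theorem}\label{thm-quant}
Under the hypotheses of Theorem \ref{thm-main}, let $0<\alpha<1$. Every smooth admissible solution of \eqref{main} satisfies
\begin{equation}\label{quant}
[\nabla u]_\alpha\le C\Big(1+\sup_\Omega|\nabla u|\Big)^{1+\alpha},
\end{equation}
where $C$ depends only on $\alpha,k,\Omega,\chi,\varphi,\underline u$ and a bound for $|(e^b\psi)^{1/k}|_{C^2(\bar\Omega)}$.
\end{theorem}

No lower bound for $\psi$ enters \eqref{quant}, so degenerate equations can be treated too.

\begin{theorem}\label{thm-deg}
Let $\Omega$ and $\varphi$ be as in Theorem \ref{thm-main}. Let $\psi\ge0$, $\psi\not\equiv0$ and $\psi^{1/k}\in C^{1,1}(\bar\Omega)$. Then for some constant $b$ the equation in \eqref{main} has a viscosity solution $u$ with $u\in C^{1,\alpha}(\bar\Omega)$ for all $\alpha<1$ and $u_\nu=\varphi$.
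\end{theorem}

One can also place the free constant in the boundary condition, as in \cite{LTU,QX}:
\begin{equation}\label{add}
\sigma_k(\lambda(\g[u]))=\psi\ \text{ in }\Omega,\qquad u_\nu=\varphi+c\ \text{ on }\partial\Omega .
\end{equation}

\begin{theorem}\label{thm-add}
Let $\Omega$ satisfy \eqref{levi}, and let $\varphi$ and $\psi>0$ be smooth. Problem \eqref{add} has a smooth admissible solution for some constant $c$ if and only if there is an admissible $\bar u$ such that $\sigma_k(\lambda(\g[\bar u]))\le\psi$ and $\bar u_\nu-\varphi$ is constant. This is always the case when $\chi=0$ and $\varphi$ is constant.
\end{theorem}

The condition in Theorem \ref{thm-add} is a real restriction.

\begin{theorem}\label{thm-non}
Let $\chi=0$ and $2\le k<n$. There are a domain $\Omega\subset\C^n$ satisfying \eqref{levi}, a function $\varphi\in C^\infty(\partial\Omega)$ and a constant $\psi>0$ such that \eqref{add} has no admissible solution for any $c$.
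\end{theorem}

Finally, the proofs cover real equations, with no convexity assumption.

\begin{theorem}\label{thm-real}
Theorems \ref{thm-main}, \ref{thm-quant}, \ref{thm-deg} and \ref{thm-add} hold for $\Omega\subset\R^n$ and $\g[u]=\chi+D^2u$, where $\chi$ is symmetric and the $\kappa_i$ in \eqref{levi} are the principal curvatures of $\partial\Omega$.
\end{theorem}

\begin{remark}
We treat Euclidean domains and boundary data independent of $u$. We do not know whether the solution in Theorem \ref{thm-deg} is $C^{1,1}$, or whether \eqref{add} is always solvable on strictly convex domains in $\C^n$.
\end{remark}

Section \ref{sec-sketch} fixes notation and outlines the argument, and Section \ref{sec-lemmas} collects lemmas. The boundary estimate is proved in Section \ref{sec-bdy}, Theorem \ref{thm-quant} in Section \ref{sec-global}, and the second order estimate in Section \ref{sec-second}. We solve the equations in Section \ref{sec-solve} and discuss \eqref{add} in Section \ref{sec-other}.

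\section{Sketch of the proof of main estimates}\label{sec-sketch}

The real and complex cases are proved together, with the following notation.
\begin{itemize}
\item $\mathbb K$ is $\R$ or $\C$, and $\mathbb K^n=\R^N$. The group $G$ is $O(n)$ or $U(n)$ respectively, and $J$ is the complex structure.
\item For a real symmetric $N\times N$ matrix $P$, we let $\lambda(P)\in\R^n$ be the eigenvalues of $P$ if $\mathbb K=\R$, and those of the complex linear map $\frac14(P+J^TPJ)$ if $\mathbb K=\C$. Representing $\chi$ by a real symmetric matrix, we write $\g[u]=\chi+D^2u$ in both cases. We set
\[
\cC=\{P:\lambda(P)\in\Gamma_k\},\qquad F(P)=\sigma_k^{1/k}(\lambda(P)).
\]
\item $d$ is the distance to $\partial\Omega$. The function $\varrho\in C^\infty(\R^N)$ equals the signed distance near $\partial\Omega$ and is negative in $\Omega$. We put $\nu=\nabla\varrho$ and $\sS=D^2\varrho$. Thus $|\nu|=1$ and $\sS\nu=0$ near $\partial\Omega$.
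\item For a solution $u$ we put $a=DF(\g[u])$, $L=\tr(aD^2)$, $\cT=\tr a$ and $|p|_a^2=p^Tap$. The least eigenvalue of $a$ is $a_{\min}$. Also
\[
w=\nu\cdot\nabla u,\qquad K=1+\sup_{x\ne y}\frac{|u(x)-u(y)|}{|x-y|}.
\]
Since $\Omega$ is smooth, $K$ is comparable to $1+\sup|\nabla u|$.
\end{itemize}
The letters $C,c$ denote positive constants under control.

\subsection*{Outline of the proof of Theorem \ref{thm-quant}}

After a reduction to $\varphi=0$, Proposition \ref{prop-bdy} bounds $w$ in terms of the oscillation of $\nabla u$ at a scale $r$ which we may choose freely. For $\alpha<1$, the constant in this bound becomes small when $r$ is large compared with the scale under study. There is no such gain for $\alpha=1$.

We then apply the maximum principle to the second difference $u(x)+u(y)-2u(z)$, in the manner of Ishii-Lions \cite{IL}. The curvature of the boundary is offset by a weight $e^{h(v)}$, where $v$ is $u$ minus a subsolution and $h'$ is large. The weight produces a bad term $h'^2|\nabla v|_a^2$. To cancel it, we differentiate at $x$ and $y$ along frames rotated by opposite elements of $G$. This rotation, and a term $(u(x)-u(y))^2$ in the test function, are finite difference versions of devices in Krylov's method of quasiderivatives \cite{Kr}. The cancellation itself corresponds to the treatment of third order terms in \cite{HMW}.

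\subsection*{Outline of the gradient and second order estimates}

The gradient bound follows from \eqref{quant} by rescaling. In place of a Liouville theorem we use a uniform modulus of continuity. This substitution appears in Chu-Liu \cite{CL}; see also Guo-Song \cite{GS}. Once $u$ is bounded in $C^{1,\alpha}$ with $\alpha$ close to $1$, the positivity of $\psi$ gives $|u_{\nu\nu}|\le C(1+\sup|D^2u|)^{1/2}$, and a mollification of $u$ provides a barrier which closes the estimate. For real Hessian equations, Urbas \cite{Ur} proved an interior result of the same kind: $C^{1,\alpha}$ bounds with $\alpha$ large enough imply second derivative bounds.

\section{Lemmas}\label{sec-lemmas}

\subsection{The operator and the subsolution}

Recall from \cite{CNS} that $\cC$ is an open convex cone containing the positive definite matrices, and that $F$ is elliptic, concave and homogeneous of degree one on $\cC$. In particular $F(P+P')\ge F(P)+F(P')$ and $F(P)\le C\tr P$.

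\begin{lemma}\label{lem-alg}
Let $P\in\cC$ and $a=DF(P)$.
\begin{enumerate}
\item[(i)] $a$ is positive definite and $\mathbb K$-linear, $\tr(aP)=F(P)$, and
\[
\tr(gag^TP')\ge F(P')\qquad\text{for all }g\in G,\ P'\in\overline\cC .
\]
\item[(ii)] $F(P')\ge c(\det P')^{1/N}$ for $P'\ge0$. Moreover $\cT\ge c$ and $a_{\min}\ge c\,\cT^{1-N}$.
\item[(iii)] If $c_1\le F(P)\le C_1$, $|P|\le R$ and $R\ge1$, then $P-cR^{1-k}I\in\cC$ and $\cT\le CR^{k-1}$, with constants depending on $c_1,C_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Concavity and homogeneity give $\tr(aP)=F(P)$ and $F(P')\le\tr(aP')$. Replacing $P'$ by $g^TP'g$ gives the inequality in (i). In the complex case $F(P)$ depends only on $P+J^TPJ$, so $a$ commutes with $J$.

The first claim of (ii) follows from Maclaurin's inequality and $\det(P'+J^TP'J)\ge\det P'$. Taking $P'=a^{-1}$ in (i) then gives $\det a\ge c$, which implies the other two.

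For (iii), the derivative of $t\mapsto\sigma_k(\lambda(P-tI))$ is bounded by $CR^{k-1}$ on $[0,1]$. So this function stays positive for $t\le cR^{1-k}$, and $P-tI$ stays in $\cC$, because $\Gamma_k$ is a component of $\{\sigma_k>0\}$. By (i), $t\cT\le F(P)$ for such $t$.
\end{proof}

\begin{lemma}\label{lem-rho}
There is $\rho\in C^\infty(\bar\Omega)$ with $D^2\rho\in\cC$ on $\bar\Omega$, $\rho<0$ in $\Omega$, and $\rho=0$, $\rho_\nu\ge1$ on $\partial\Omega$. If $\varphi$ has a subsolution, then it has a smooth one with $\underline u_\nu=\varphi$.
\end{lemma}

\begin{proof}
The Hessian of $e^{t\varrho}$ is a positive multiple of $\sS+t\nu\nu^T$. This is a bordered matrix whose corner entry tends to infinity with $t$. On $\partial\Omega$, one eigenvalue tends to $+\infty$ and the others tend to a positive multiple of $(\kappa_1,\dots,\kappa_{n-1})$; see \cite[Lemma 1.2]{CNS} and its quantitative form in \cite[Section 3]{Yuan}. By \eqref{levi}, the Hessian of $e^{t\varrho}-1$ lies in $\cC$ near $\partial\Omega$ for large $t$. We take for $\rho$ a regularized maximum of this function and $t^{-2}_1|x|^2-t_1^{-1}$, with $t_1$ large.

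After smoothing $\underline u$ and subtracting a small multiple of $\rho$, we may assume that $q=(\varphi-\underline u_\nu)/\rho_\nu$ is positive. Extend $q$ to a smooth positive function on $\bar\Omega$. By the Cauchy-Schwarz inequality,
\[
D^2\big(t^{-1}q(e^{t\rho}-1)\big)\ge qe^{t\rho}D^2\rho-Ct^{-1}I .
\]
So $\underline u+t^{-1}q(e^{t\rho}-1)$ is admissible for large $t$, and its normal derivative is $\varphi$.
\end{proof}

Replacing $u$ by $u-\underline u$ and $\chi$ by $\g[\underline u]$, we are reduced to
\begin{equation}\label{red}
F(\chi+D^2u)=f>0\ \text{ in }\Omega,\qquad u_\nu=0\ \text{ on }\partial\Omega,\qquad \sup u=0,
\end{equation}
where now $\chi\in\cC$ on $\bar\Omega$. Until Section \ref{sec-solve}, $u$ is a smooth admissible solution of \eqref{red} with $|f|_{C^2}\le C$. Fix $\delta>0$ such that $\chi-\delta D^2\rho-\delta I\in\cC$, and let $v=u+\delta\rho+\text{const}$, normalized by $\inf v=0$. By Lemma \ref{lem-alg},
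\begin{equation}\label{basic}
\Delta u\ge-C,\qquad L\rho\ge c\cT,\qquad Lv\le C-\delta\cT,\qquad |L\nabla u|\le C\cT .
\end{equation}
The last inequality comes from differentiating the equation.

\subsection{Modulus of continuity}

The next proof combines the use of the Alexandrov-Bakelman-Pucci argument in \cite{Bl,Sz} with its Neumann form in \cite{Ca}.

\begin{lemma}\label{lem-mod}
We have $|u|\le C$ and $|u(x)-u(y)|\le\omega(|x-y|)$, where $\omega$ is increasing, $\omega(0+)=0$, and $\omega$ does not depend on the solution.
\end{lemma}

\begin{proof}
Let $u'$ be admissible with $u'_\nu\le-t$, where $t>0$. We claim that
\begin{equation}\label{stab}
\sup(u'-u)\le Ct+Ct^{-N}\int_\Omega(u'-u)_+ .
\end{equation}
For $|p|<t$, the function $u-u'-p\cdot x$ has positive outer normal derivative, so its minimum points are interior. Let $\mathcal P$ be the set of all these points. On $\mathcal P$ we have $D^2(u-u')\ge0$, hence $f\ge F(D^2(u-u'))$ and $\det D^2(u-u')\le C$. The gradient of $u-u'$ maps $\mathcal P$ onto the ball $\{|p|<t\}$, so $|\mathcal P|\ge ct^N$. Since $u'-u\ge\sup(u'-u)-Ct$ on $\mathcal P$, \eqref{stab} follows.

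The Neumann Green function is bounded below, so $\Delta u\ge-C$ and $\sup u=0$ give $\int|u|\le C$. Taking $u'=-\delta\rho$ in \eqref{stab} yields $|u|\le C$. If $\tilde u$ is a second solution, with another right-hand side, take $u'=(1-t)\tilde u-t\delta\rho$. By symmetry we get
\[
\|u-\tilde u\|_{L^\infty}\le Ct+Ct^{-N}\|u-\tilde u\|_{L^1},\qquad 0<t<1 .
\]
Uniformly bounded functions with $\Delta u\ge-C$ form a precompact set in $L^1(\Omega)$. Hence the solutions form a totally bounded set in $C(\bar\Omega)$, and they are equicontinuous.
\end{proof}

\subsection{One-sided second differences}

\begin{lemma}\label{lem-holder}
Let $0<\alpha<1$, $z\in\bar\Omega$, $r_0>0$ and $M\ge1$. Suppose that
\[
u(x)+u(y)-2u\Big(\frac{x+y}2\Big)\le M|x-y|^{1+\alpha}
\]
for every segment $[x,y]\subset\Omega\cap B_{r_0}(z)$. Then $|\nabla u(p)-\nabla u(z)|\le CM|p-z|^\alpha$ for all $p\in\bar\Omega\cap B_{cr_0}(z)$. The constants do not depend on $z$, $r_0$ or $M$.
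\end{lemma}

\begin{proof}
Let $B_r(p)\subset\Omega\cap B_{r_0}(z)$, and let $l_p$ be the first order Taylor polynomial of $u$ at $p$. Apply the hypothesis to the segments $[p,p+2^{-j}(x-p)]$, multiply by $2^j$, and sum over $j\ge0$. This gives $u-l_p\le CMr^{1+\alpha}$ on $B_r(p)$. As $\Delta u\ge-C$, the mean of $u-l_p$ on this ball is at least $-Cr^2$. So the mean of $|u-l_p|$ is at most $CMr^{1+\alpha}$. If $B_{r'}(p')$ is another such ball, with $r/2\le r'\le2r$ and $|p-p'|\le r/4$, comparing $l_p$ and $l_{p'}$ on $B_{r/4}(p)$ gives $|\nabla u(p)-\nabla u(p')|\le CMr^\alpha$.

Since $\Omega$ is smooth, two points of $\bar\Omega$ at distance $s$ can be joined by a chain of such balls in $\Omega$, possibly infinite at both ends. The chain stays within distance $Cs$ of the points, and it contains a bounded number of balls of radius comparable to $2^{-j}s$ for each $j\ge0$. Summing along the chain proves the lemma.
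\end{proof}

\section{Quantitative boundary estimate}\label{sec-bdy}

The barrier below is modelled on the one in \cite[Section 5]{Yuan}. The parameter $m$ takes the place of the gradient bound there.

\begin{proposition}\label{prop-bdy}
Let $z\in\bar\Omega$, $r\ge0$ and $m\ge K$, and suppose that
\begin{equation}\label{hyp}
|\nabla u(p)-\nabla u(z)|\le m\,(r+|p-z|)\qquad\text{for all }p\in\bar\Omega .
\end{equation}
Then
\[
|w(p)|\le Cm\,\big(r^2+|p-z|^2+d(p)\big)\qquad\text{for all }p\in\bar\Omega .
\]
\end{proposition}

\begin{proof}
Let $Q^2=\tr(D^2u\,a\,D^2u)$. By \eqref{basic},
\begin{equation}\label{Lw}
|Lw|\le CK\cT+CQ\sqrt\cT,\qquad L|\nabla u-\nabla u(z)|^2\ge2Q^2-CK\cT .
\end{equation}
Consider
\[
\Psi=\pm w+\frac1m|\nabla u-\nabla u(z)|^2-2m\,(r^2+|p-z|^2)+Bm\rho .
\]
Since $CQ\sqrt\cT\le2Q^2/m+Cm\cT$, we have $L\Psi\ge(cB-C)m\cT\ge0$ for a large constant $B$. On $\partial\Omega$ we have $w=\rho=0$, so $\Psi\le0$ there by \eqref{hyp}. Hence $\Psi\le0$ in $\Omega$. As $|\rho|\le Cd$, this is the assertion.
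\end{proof}

\section{Quantitative global estimate}\label{sec-global}

In this section we prove Theorem \ref{thm-quant}, in the form $[\nabla u]_\alpha\le CK^\beta$ with $\beta=1+\alpha$.

\subsection{Preliminaries}

We shall choose three constants in this order: $A$ large, $\eps$ small and $\Lambda_0$ large. The constants $C,c$ are independent of all three, while $C_A$ may depend on $A$. Inequalities are asserted for $\eps$ small enough given $A$, and for $\Lambda_0$ large enough given $A$ and $\eps$.

By Lemma \ref{lem-mod}, $0\le v\le V$ for a uniform constant $V>0$. Put
\[
h(t)=At\Big(2-\frac t{2V}\Big),\qquad \gamma=e^{h(v)} .
\]
Then $A\le h'\le2A$ and $h''=-A/V$ on $[0,V]$, and $1\le\gamma\le C_A$. For $x,y,z\in\bar\Omega$ with $x\ne y$, define
\begin{gather*}
\xi=x-y,\qquad \eta=x+y-2z-\tfrac12(\nu(z)\cdot\xi)\,\sS(z)\xi,\\
s=u(x)-u(y),\qquad \cD=u(x)+u(y)-2u(z),\\
\mathcal W=|\xi|^\beta\Big(\gamma(z)-\eps\frac{s^2}{K^2|\xi|^2}+\eps\frac{|\eta|^2}{K^2|\xi|^4}\Big).
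\end{gather*}
The quadratic term in $\eta$ is a finite difference form of the correction for mixed derivatives in \cite{LTU}. Since $|s|\le K|\xi|$, we have $\mathcal W\ge\frac12\gamma(z)|\xi|^\beta$. Let
\[
M=\sup\,\cD/\mathcal W .
\]
If $z=(x+y)/2$, then $|\eta|\le C|\xi|^2$, and so, when $M\geq0$,
\begin{equation}\label{mid}
\cD\le CM\gamma(z)|\xi|^\beta .
\end{equation}
By Lemma \ref{lem-holder} it is enough to show that $M\le\Lambda_0K^\beta$. \emph{We assume from now on that $M>\Lambda_0K^\beta$ and derive a contradiction.}

As $u$ is smooth, $\cD\le C(u)(|\xi|^2+|\eta|)$. On the other hand $\mathcal W\ge c(u,\eps)|\xi|^{\beta-2}(|\xi|^2+|\eta|)$. So $\cD/\mathcal W$ is at most a multiple of $|\xi|^{2-\beta}$, and the supremum is attained at a triple $(x,y,z)$ with $x\ne y$. There the function
\[
\Phi=\cD-W,\qquad W=M\mathcal W,
\]
attains its maximum value $0$. At this triple we write
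\[
\gamma=\gamma(z),\qquad \Lambda=M|\xi|^{\beta-2},\qquad \mu=\frac{\eps\Lambda}{K^2|\xi|^2}.
\]
We regard $W$ as a function of $(\xi,\eta,s,v(z))$, and denote its partial derivatives by subscripts.

\begin{lemma}\label{lem-size}
At the maximum point,
\begin{equation}\label{size1}
K|\xi|\le C\Lambda_0^{-1/\beta},\qquad \Lambda\ge\Lambda_0K^2,\qquad \Lambda|\xi|^2\le C,\qquad |\eta|\le CK|\xi|^2,
\end{equation}
and $|x-z|,|y-z|\le|\xi|$. Moreover $W_\xi=\kappa\Lambda\xi$ with $\gamma\le\kappa\le3\gamma$, and
\begin{equation}\label{size2}
|W_s|\le\frac{2\eps\Lambda|\xi|}K\le8\eps,\qquad |W_\eta|=2\mu|\eta|\le\frac{C\eps\Lambda}K,\qquad W_v=h'\gamma\Lambda|\xi|^2\le1 .
\end{equation}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{touch}
\tfrac12\gamma\Lambda|\xi|^2\le W=\cD\le C .
\end{equation}
Thus $M|\xi|^\beta\le C$, which gives the first and third inequalities in \eqref{size1}. The second follows from $\Lambda\ge\Lambda_0K^2(K|\xi|)^{\beta-2}$.

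There is $z'\in\bar\Omega$ within distance $C|\xi|^2$ of $(x+y)/2$. Then $|z-z'|\le|\eta|+C|\xi|^2$, and $\Phi(x,y,z')\le\Phi(x,y,z)$ gives
\[
\mu|\eta|^2\le C\mu|\xi|^4+C_AK(|\eta|+|\xi|^2).
\]
For $\theta=|\eta|/(K|\xi|^2)$ this implies $\theta^2\le C+C_AK^2(\theta+1)/(\eps\Lambda)$. Hence $\theta\le C$. In particular $|x+y-2z|\le CK|\xi|^2\le|\xi|$, so $|x-z|,|y-z|\le|\xi|$.

It follows that $\cD\le2K|\xi|$ and $\cD\le2\omega(|\xi|)$. By \eqref{touch}, $\Lambda|\xi|\le4K$ and $W_v\le8A\,\omega(|\xi|)\le1$. The rest follows by differentiating $W$; note that $\kappa=\beta\gamma+O(\eps)$ and $1<\beta<2$.
\end{proof}

\subsection{First ingredient of the proof: the boundary}

\begin{lemma}\label{lem-int}
If $A$ is large, the points $x,y,z$ all lie in $\Omega$.
\end{lemma}

\begin{proof}
Suppose that one of them lies on $\partial\Omega$. Write $\nu=\nu(z)$, $\sS=\sS(z)$, $\xi_\nu=\nu\cdot\xi$ and $\eta_\nu=\nu\cdot\eta$. As $\sS\nu=0$, we have $\eta_\nu=\nu\cdot(x+y-2z)$. Put
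\[
\dd=|\xi_\nu|+|\eta_\nu|+|\xi|^2,\qquad \ell(p)=\varrho(z)+\nu\cdot(p-z).
\]
For $p\in\{x,y,z\}$ we have $|\ell(p)-\varrho(p)|\le C|\xi|^2$. The values of $\ell$ at the three points differ by at most $\dd$, and $\varrho$ vanishes at one of them. Therefore
\[
|\ell(p)|+d(p)\le C\dd,\qquad p\in\{x,y,z\}.
\]

\smallskip\noindent\textbf{Step 1: the estimate for $w$.}
On $B_{1/(AK)}(z)$ the weight is at most $C\gamma$. So \eqref{mid} and Lemma \ref{lem-holder} give
\[
|\nabla u(p)-\nabla u(z)|\le\begin{cases}CM\gamma|p-z|^\alpha&\text{if }|p-z|\le c/(AK),\\ C_AM|p-z|^\alpha&\text{for all }p\in\bar\Omega.\end{cases}
\]
Let $r=R|\xi|$, where $R\ge1$ will be fixed independently of $A$. For $p$ in the first range we use $|p-z|^\alpha\le r^{\alpha-1}(r+|p-z|)$. For all other $p$ we have $C_A|p-z|^\alpha\le r^{\alpha-1}|p-z|$, since $Kr$ is as small as we please by \eqref{size1}. Hence \eqref{hyp} holds with
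\[
m=CM\gamma r^{\alpha-1}=CR^{\alpha-1}\gamma\Lambda\ge K .
\]
Proposition \ref{prop-bdy} yields
\begin{equation}\label{wsmall}
|w(p)|\le C\gamma\Lambda\big(R^{\alpha-1}\dd+R^2|\xi|^2\big),\qquad p\in\{x,y,z\}.
\end{equation}

\smallskip\noindent\textbf{Step 2: a variation of the triple.}
Let $\tau=C_1A|\xi|^2$, with $C_1\ge1$ to be chosen. Move each point $p\in\{x,y,z\}$ with velocity
\[
-(\ell(p)+\tau)\,\nu(p),
\]
and let $X$ denote the derivative along this motion. For large $A$ the velocity points strictly inward at boundary points. Hence $X\Phi\le0$.

We have $\nu(x)=\nu+\frac12\sS\xi+O(K|\xi|^2)$ and $\nu(y)=\nu-\frac12\sS\xi+O(K|\xi|^2)$. It follows that
\begin{align*}
X\xi&=-\xi_\nu\nu+O\big((\dd+\tau)|\xi|\big),\\
X(x+y-2z)&=-\eta_\nu\nu-\tfrac12\xi_\nu\sS\xi+O\big((\dd+\tau)K|\xi|^2\big),\\
X\big((\nu\cdot\xi)\sS\xi\big)&=-\xi_\nu\sS\xi+O\big((\dd+\tau)|\xi|^2\big).
\end{align*}
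The last line uses $\sS\nu=0$. The terms $\xi_\nu\sS\xi$ cancel in $X\eta$, so
\[
X\eta=-\eta_\nu\nu+O\big((\dd+\tau)K|\xi|^2\big).
\]
Now
\begin{align*}
X\Phi={}&(1-W_s)Xu(x)+(1+W_s)Xu(y)-(2+W_v)Xu(z)\\
&-\delta W_v\,X\rho(z)-W_\xi\cdot X\xi-W_\eta\cdot X\eta .
\end{align*}
In the first line $Xu(p)=-(\ell(p)+\tau)w(p)$, and the coefficients are bounded by $3$. For the second line we use Lemma \ref{lem-size}, the inequality $2\mu\ge\gamma\Lambda$, and $\frac12\le\nu\cdot\nabla\rho\le C$ near $\partial\Omega$:
\begin{align*}
-\delta W_v\,X\rho(z)&\ge A\gamma\Lambda|\xi|^2(c\tau-C\dd),\\
-W_\xi\cdot X\xi-W_\eta\cdot X\eta&\ge\gamma\Lambda(\xi_\nu^2+\eta_\nu^2)-C\gamma\Lambda|\xi|^2(\dd+\tau).
\end{align*}
Let $t=\dd/|\xi|^2$, and note that $\xi_\nu^2+\eta_\nu^2\ge\frac13\dd^2-|\xi|^4$. Inserting \eqref{wsmall} and dividing by $\gamma\Lambda|\xi|^4$, we obtain
\[
0\ge\tfrac13t^2-1+cC_1A^2-CAt-C(t+C_1A)(R^{\alpha-1}t+R^2).
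\]
First fix $C_1$ so that $\frac13t^2+cC_1A^2-CAt\ge\frac16(t^2+A^2)$ for all $t$ and $A$. Since $\alpha<1$, we can then fix $R$ so that $CR^{\alpha-1}(t+C_1A)t\le\frac1{12}(t^2+A^2)$. What remains is
\[
0\ge\tfrac1{12}(t^2+A^2)-1-CR^2(t+C_1A),
\]
which is false for large $A$.
\end{proof}

We now fix $A$.

\subsection{Second ingredient of the proof: the interior}

Let $a$ be evaluated at $z$, and let $e_1,\dots,e_N$ be the columns of $a^{1/2}$. Set
\[
E=|\nabla v(z)|_a,\qquad Z=E+\sqrt\cT,\qquad Y=\frac{K|\xi|_a}{|\xi|}.
\]
Let $\langle\cdot,\cdot\rangle$ be the $\mathbb K$-valued inner product, linear in its first argument. Define
\[
q=-\frac{h'}{2\beta}\nabla v(z),\qquad \Theta p=\langle p,q\rangle\xi-\langle p,\xi\rangle q,\qquad g=e^\Theta .
\]
The map $\Theta$ is skew-adjoint and $\mathbb K$-linear, so $g\in G$. Also
\begin{equation}\label{Theta}
|\Theta|\le C_AK|\xi|\le\eps,\qquad \Big(\sum_j|\Theta e_j|^2\Big)^{1/2}\le C_A|\xi|(E+Y).
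\end{equation}
We differentiate functions of $(x,y,z)$ along the constant vectors
\[
V_j=(ge_j,\ g^{-1}e_j,\ e_j),\qquad j=1,\dots,N .
\]
A dot denotes the list of these $N$ derivatives, with its Euclidean norm, and $\cL=\sum_j\partial_{V_j}^2$. By Lemma \ref{lem-int}, $\cL\Phi\le0$.

Put $\zeta_j=2\langle e_j,q\rangle$. Then $\operatorname{Re}\zeta_j=-h'\dot v_j/\beta$. Moreover
\begin{equation}\label{conf}
\sum_j(\operatorname{Im}\zeta_j)^2\le\sum_j(\operatorname{Re}\zeta_j)^2 .
\end{equation}
This is trivial in the real case, and it is an equality in the complex case because $a$ commutes with $J$. Expanding $g\pm g^{-1}$ and using \eqref{Theta}, we find $\cL\xi=0$ and
\begin{gather}
\dot\xi=(\zeta_j\xi)_j+O\big(C_A|\xi|(Y+\eps E)\big),\qquad |\dot\xi|\le C_A|\xi|(E+Y),\label{xidot}\\
|\dot\eta|\le C_AK|\xi|^2(Z+Y),\qquad |\cL\eta|\le C_A|\xi|^2(Z+Y)^2 .\label{etadot}
\end{gather}
Write $W=W_0-W_1+W_2$, where
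\[
W_0=Me^{h(v)}|\xi|^\beta,\qquad W_1=\eps MK^{-2}|\xi|^{\beta-2}s^2,\qquad W_2=\eps MK^{-2}|\xi|^{\beta-4}|\eta|^2 .
\]
Then
\begin{equation}\label{split}
\cL\Phi=(\cL\cD-W_s\cL s)-\cL W_0+(\cL W_1+W_s\cL s)-\cL W_2 .
\end{equation}
We estimate these terms in turn.

\smallskip\noindent\textbf{Step 1: the equation.}
Let $\Pi(p,\Theta)=f(p)-\tr(e^\Theta ae^{-\Theta}\chi(p))$. By Lemma \ref{lem-alg}(i),
\[
\cL u(x)\ge\Pi(x,\Theta),\qquad \cL u(y)\ge\Pi(y,-\Theta),\qquad \cL u(z)=\Pi(z,0).
\]
The $C^2$ norm of $\Pi$ on $\{|\Theta|\le1\}$ is at most $C\cT$. The coefficients $1\pm W_s$ are positive. By Taylor's formula, Lemma \ref{lem-size} and \eqref{Theta},
\begin{equation}\label{step1}
\cL\cD-W_s\cL s\ge-C_A\cT\big(K^2|\xi|^2+|W_s|K|\xi|\big)\ge-C_A\eps\Lambda|\xi|^2Z^2 .
\end{equation}

\smallskip\noindent\textbf{Step 2: the weight.}
We have
\[
\frac{\cL W_0}{W_0}=h'Lv+h''E^2+\beta\,\cL\log|\xi|+\big|h'\dot v+\beta(\log|\xi|)^{\textstyle\cdot}\big|^2 .
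\]
The Hessian of $\log|\xi|$ in the direction $\zeta\xi$ equals $(\operatorname{Im}\zeta)^2-(\operatorname{Re}\zeta)^2$. So \eqref{conf} and \eqref{xidot} give
\[
\cL\log|\xi|\le C_A(Y+\eps E)(Y+E).
\]
The first derivative of $\log|\xi|$ in that direction is $\operatorname{Re}\zeta$. By the choice of $q$,
\[
\big|h'\dot v+\beta(\log|\xi|)^{\textstyle\cdot}\big|\le C_A(Y+\eps E).
\]
By Lemma \ref{lem-alg}(ii), either $\cT$ is large or $a_{\min}\ge c$. Since $a_{\min}\le Y^2$, \eqref{basic} implies $Lv\le-\frac\delta2\cT+CY^2$. Together with $h''=-A/V$ and $W_0=\gamma\Lambda|\xi|^2$, this gives
\begin{equation}\label{step2}
-\cL W_0\ge\Lambda|\xi|^2\big(cZ^2-C_AY^2\big).
\end{equation}

\smallskip\noindent\textbf{Step 3: the auxiliary terms.}
Using $|s|\le K|\xi|$ and the Cauchy-Schwarz inequality,
\[
\cL W_1+W_s\cL s\ge\eps\Lambda K^{-2}|\dot s|^2-C\eps\Lambda|\dot\xi|^2 .
\]
By \eqref{size1}, \eqref{xidot} and \eqref{etadot},
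\[
|\cL W_2|\le C\mu\Big(|\dot\eta|^2+\frac{|\eta|^2|\dot\xi|^2}{|\xi|^2}+|\eta||\cL\eta|\Big)\le C_A\eps\Lambda|\xi|^2(Z+Y)^2 .
\]
Inserting these bounds, \eqref{step1} and \eqref{step2} in \eqref{split}, we get for small $\eps$
\begin{equation}\label{almost}
0\ge\Lambda|\xi|^2\big(cZ^2-C_AY^2\big)+\eps\Lambda K^{-2}|\dot s|^2 .
\end{equation}

\smallskip\noindent\textbf{Step 4: the bound for $Y$.}
Let $p_\pm=\nabla u(x)\pm\nabla u(y)$. The derivatives of $\Phi$ along $(e,-e,0)$ and $(e,e,e)$ vanish for every $e\in\R^N$. Along these directions the derivative of $\eta$ is $O(|\xi||e|)$ and $O(|\xi|^2|e|)$ respectively. By Lemma \ref{lem-size},
\begin{align*}
p_--W_sp_+&=2\kappa\Lambda\xi+O(\eps\Lambda|\xi|/K),\\
p_+-W_sp_-&=2\nabla u(z)+W_v\nabla v(z)+O(1).
\end{align*}
Since $\nabla u-\nabla v$ is bounded, the second identity gives $|p_+|_a\le|p_-|_a+CZ$. The first identity and \eqref{size2} then give
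\[
Y\le\frac K{\Lambda|\xi|}|p_-|_a+C\eps Z .
\]
Next, $\dot s_j=\nabla u(x)\cdot ge_j-\nabla u(y)\cdot g^{-1}e_j$, so \eqref{Theta} implies
\[
|p_-|_a\le|\dot s|+C_AK|\xi|(E+Y).
\]
As $C_AK^2/\Lambda\le\eps$, we conclude that
\[
Y\le\frac{2K}{\Lambda|\xi|}|\dot s|+C\eps Z .
\]

\subsubsection*{Completion of the proof of Theorem \ref{thm-quant}}

Substituting the last bound in \eqref{almost} gives
\[
0\ge(c-C_A\eps^2)\Lambda|\xi|^2Z^2+\Big(\frac{\eps\Lambda}{K^2}-\frac{C_AK^2}\Lambda\Big)|\dot s|^2 .
\]
For small $\eps$ the first term is positive. For large $\Lambda_0$ the second is nonnegative, because $\Lambda\ge\Lambda_0K^2$. This contradiction shows that $M\le\Lambda_0K^\beta$. \qed

\section{Gradient and second order estimates}\label{sec-second}

\subsection{The gradient estimate}

\begin{proposition}\label{prop-c1a}
For every $\alpha<1$ we have $|u|_{C^{1,\alpha}(\bar\Omega)}\le C_\alpha$, where $C_\alpha$ does not depend on $\inf f$.
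\end{proposition}

\begin{proof}
For small $r$, Taylor's formula in an interior cone of size $r$ gives
\[
\sup|\nabla u|\le C\big(\omega(r)/r+r^\alpha[\nabla u]_\alpha\big).
\]
Take $r=\theta/K$ and apply Theorem \ref{thm-quant}. Then
\[
K\le C+C\big(\theta^{-1}\omega(\theta/K)+\theta^\alpha\big)K .
\]
Fix $\theta$ with $C\theta^\alpha\le\frac14$. By Lemma \ref{lem-mod} the inequality fails for large $K$. So $K\le C$, and Theorem \ref{thm-quant} completes the proof.
\end{proof}

In the rest of this section the constants also depend on $\inf f>0$. We put
\[
H=1+\sup|D^2u|,\qquad m_0=N(k-1),
\]
and fix $\alpha<1$ with $(m_0+1)(1-\alpha)\le\frac12$. In particular $\alpha>(k-1)(1-\alpha)$. We may assume that $H$ is large.

\subsection{Double normal case}

\begin{lemma}\label{lem-nn}
On $\partial\Omega$ we have $|u_{\nu\nu}|\le CH^{1/2}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-alg}, $\cT\le CH^{k-1}$ and hence $a_{\min}\ge cH^{-m_0}\cT$. By \eqref{Lw} and Proposition \ref{prop-c1a}, $|Lw|\le CH\cT$ and $|w|\le Cd^\alpha$. Let $r=H^{-m_0-1}$ and $B=C_2r^{\alpha-1}$. On $\{d\le r\}$ consider $\Psi=-Bd+Bd^2/(2r)$. For large $C_2$,
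\[
L\Psi\ge Br^{-1}a_{\min}-CB\cT\ge B(cH-C)\cT\ge|Lw| ,
\]
and $\Psi\le-|w|$ on $\{d=0\}\cup\{d=r\}$. The maximum principle gives $|w|\le Bd$. Hence $|u_{\nu\nu}|=|w_\nu|\le B\le CH^{1/2}$ on $\partial\Omega$.
\end{proof}

\subsection{The global estimate}

\begin{lemma}\label{lem-Xi}
For every $R>0$ there is $\Xi\in C^\infty(\bar\Omega)$ with $|\Xi|_{C^1}\le1$ and $L\Xi\ge R\cT-C_R$.
\end{lemma}

\begin{proof}
Choose a finite partition of unity $\{\vartheta_i\}$ on $\bar\Omega$ and vectors $p_i$ such that $B_r(x+rp_i)\Subset\Omega$ for all small $r$ and all $x\in\bar\Omega\cap\operatorname{supp}\vartheta_i$. Let $u_i(x)$ be the standard mollification of $u$ at scale $r$, evaluated at $x+rp_i$. By Proposition \ref{prop-c1a},
\[
|u_i-u|_{C^1}\le Cr^\alpha,\qquad |D^2u_i|\le Cr^{\alpha-1}.
\]
Up to an error $O(r)$, the matrix $\g[u_i]$ is an average $P_i$ of values of $\g[u]$. By concavity and $F\le C\tr$, we have $P_i\in\cC$ and $F(P_i)\ge\inf f$. As $|P_i|\le Cr^{\alpha-1}$, the argument for the first claim of Lemma \ref{lem-alg}(iii), which needs no upper bound on $F$, gives $P_i-cr^{(k-1)(1-\alpha)}I\in\cC$.

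Let $\tilde u=\sum\vartheta_iu_i$. Then $|\tilde u-u|_{C^1}\le C_3r^\alpha$, and $\g[\tilde u]=\sum\vartheta_iP_i+O(r^\alpha)$ because $\sum\vartheta_i=1$. Hence
\[
L(\tilde u-u)\ge\big(cr^{(k-1)(1-\alpha)}-Cr^\alpha\big)\cT-f .
\]
Since $\alpha>(k-1)(1-\alpha)$, the function $\Xi=(\tilde u-u)/(C_3r^\alpha)$ has the required properties for small $r$.
\end{proof}

\begin{proposition}\label{prop-c2}
We have $H\le C$.
\end{proposition}

\begin{proof}
Following \cite{LTU}, for $x\in\bar\Omega$ and a unit vector $\xi$ we put
\[
U(x,\xi)=D^2u(\xi,\xi)+2(\nu\cdot\xi)\,\sS(\xi,\nabla u).
\]
Since $\Delta u\ge-C$ and $H$ is large, $\max U\ge cH$. Let $(x_0,\xi)$ be a maximum point of
\[
\Psi=U+\theta H\big(\Xi+|\nabla u|^2-e^{B\rho}\big).
\]
The bracket is bounded independently of $B>0$ and $R$. So we can fix $\theta>0$, independent of $B$ and $R$, such that $U(x_0,\xi)\ge cH/2$.

Suppose that $x_0\in\partial\Omega$. Differentiating $u_\nu=0$ along a tangent vector $e$ gives
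\begin{equation}\label{mixed}
D^2u(e,\nu)=-\sS(e,\nabla u).
\end{equation}
Hence $U(x_0,e+t\nu)=D^2u(e,e)+t^2u_{\nu\nu}$. By Lemma \ref{lem-nn}, the maximizing vector $\xi$ is tangential. Differentiating the boundary condition twice then gives
\[
|\partial_\nu U(x_0,\xi)|=|D^3u(\xi,\xi,\nu)|\le CH .
\]
As $\nabla u$ is tangential, \eqref{mixed} also gives $|\partial_\nu|\nabla u|^2|\le C$. Thus $\partial_\nu\Psi\le CH+\theta H(C-B)<0$ once $B$ is fixed large enough. This is impossible at a maximum.

So $x_0\in\Omega$. By concavity $L(D^2u(\xi,\xi))\ge-C\cT$, and by \eqref{basic} we get $LU\ge-CH\cT$. Also $L|\nabla u|^2\ge ca_{\min}H^2-C\cT$ at $x_0$. Therefore
\[
0\ge\frac{L\Psi}{\theta H}\ge(R-C)\cT-C_R+ca_{\min}H^2 ,
\]
with $C$ independent of $R$. Fix $R=C+1$. Then $\cT\le C_R$, so $a_{\min}\ge c$ by Lemma \ref{lem-alg}(ii), and $H$ is bounded.
\end{proof}

\section{Solving equations}\label{sec-solve}

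The arguments of this section and of Section \ref{sec-add} apply for both choices of $\mathbb K$, so they also prove Theorem \ref{thm-real}. We shall use the following consequence of the strong maximum principle and the Hopf lemma.

\begin{lemma}\label{lem-comp}
If $u,u'$ are admissible, $F(\g[u'])\ge F(\g[u])$ in $\Omega$ and $u'_\nu\le u_\nu$ on $\partial\Omega$, then $u'-u$ is constant.
\end{lemma}

\subsection{Completion of the proof of Theorem \ref{thm-main}}

Uniqueness follows from Lemma \ref{lem-comp}. For existence we make the reduction \eqref{red}, put $f=\psi^{1/k}$, and consider
\begin{equation}\label{cont}
F(\g[u_t])=e^{b_t}f_t,\qquad (u_t)_\nu=0,\qquad\text{where } f_t=f^tF(\chi)^{1-t},\quad 0\le t\le1 .
\end{equation}
At $t=0$ the solution is $u_0=0$, $b_0=0$.

The constant $b_t$ is bounded as follows. The function $u_t+\delta\rho$ has positive outer normal derivative, so it has an interior minimum, where $\g[u_t]\ge\chi-\delta D^2\rho$. On the other hand $F\le C\tr$ and $\int\Delta u_t=0$. These two facts give
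\begin{equation}\label{bbound}
e^{b_t}\sup f_t\ge c,\qquad e^{b_t}\int_\Omega f_t\le C .
\end{equation}

The linearization of \eqref{cont} is $(\dot u,\dot b)\mapsto(L\dot u-\dot b\,e^{b_t}f_t,\ \dot u_\nu)$. On pairs with $\int\dot u=0$ it is a Fredholm operator of index zero between the usual H\"older spaces. It is injective by the Hopf lemma. So the set of $t$ for which \eqref{cont} is solvable is open.

By \eqref{bbound} and Propositions \ref{prop-c1a} and \ref{prop-c2}, the normalized solutions are bounded in $C^2(\bar\Omega)$. Hence $\g[u_t]$ stays in a compact convex subset of $\cC$, on which $F$ is a smooth, concave and uniformly elliptic function of the real Hessian. For such equations with a smooth oblique boundary condition, Lieberman-Trudinger \cite{LT} bound the $C^{2,\alpha'}(\bar\Omega)$ norm in terms of the $C^2$ norm, for some $\alpha'>0$. Schauder theory then bounds all higher derivatives. So the set of solvable $t$ is also closed, and $t=1$ gives the theorem, with $b=kb_1$. \qed

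\subsection{Completion of the proof of Theorem \ref{thm-deg}}

Approximate $\psi^{1/k}$ uniformly by smooth positive functions with bounded $C^2$ norms, and solve the corresponding problems by Theorem \ref{thm-main}. Since $\psi\not\equiv0$, the constants are bounded by \eqref{bbound}. By Proposition \ref{prop-c1a}, the normalized solutions are bounded in $C^{1,\alpha}(\bar\Omega)$ for every $\alpha<1$. A subsequence converges in $C^1(\bar\Omega)$. The limit satisfies the boundary condition, and it solves the equation in the viscosity sense. \qed

\section{The problem with an additive constant}\label{sec-other}

\subsection{Proof of Theorem \ref{thm-add}}\label{sec-add}

A solution can serve as $\bar u$, so the condition is necessary. Conversely, let $\bar u_\nu=\varphi+c_0$. For $c\ge c_0$ the function $\bar u$ is a subsolution for the data $\varphi+c$. Let $b(c)$ be the constant given by Theorem \ref{thm-main}. It is continuous in $c$, by uniqueness and the implicit function theorem.

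Comparison with $\bar u$ in Lemma \ref{lem-comp} gives $b(c_0)\le0$. Comparison with $\bar u+t\rho$, where $t=(c-c_0)/\max\rho_\nu$, gives
\[
e^{b(c)}\sup\psi\ge t^k\inf F(D^2\rho)^k .
\]
So $b(c)\to+\infty$ as $c\to+\infty$, and $b(c)=0$ for some $c$.

If $\chi=0$ and $\varphi$ is constant, solve \eqref{main} with Neumann data $1$ by Remark \ref{rem-pos}, and take for $\bar u$ a small multiple of the solution. \qed

\subsection{Proof of Theorem \ref{thm-non}}

Write $z=(z_1,z')\in\C\times\C^{n-1}$, and let
\[
\rho_0=|z'|^2+|z_1|^4-\tfrac1n|z_1|^2-1,\qquad\Omega=\{\rho_0<0\}.
\]
This is a smooth bounded domain. The complex Hessian of $\rho_0$ has eigenvalues $(4|z_1|^2-\frac1n,1,\dots,1)$, which lie in $\Gamma_{n-1}\subset\Gamma_k$. The restriction to a complex hyperplane of a Hermitian form with eigenvalues in $\Gamma_k$ has eigenvalues in $\Gamma_{k-1}$. So \eqref{levi} holds.

Let $\Sigma=\bar\Omega\cap\{z_1=0\}$, which is the closed unit ball of $\C^{n-1}$, and put
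\[
u_*=\log|z_1|+\frac{\rho_0}{2n},\qquad
\varphi=\frac{4|z_1|^2-2/n}{|\nabla\rho_0|}+\frac{|\nabla\rho_0|}{2n}.
\]
The function $\varphi$ is smooth on $\partial\Omega$, and it equals $(u_*)_\nu$ away from $\Sigma$. It vanishes on $\partial\Sigma$, where $|\nabla\rho_0|=2$.

Suppose that $u$ is admissible and $u_\nu=\varphi+c$. Since $k\ge2$, the restriction of $u$ to $\Sigma$ is strictly subharmonic. Along $\partial\Sigma$ the vector $\nu$ is the unit normal of $\partial\Sigma$ in $\C^{n-1}$, so the divergence theorem gives $c>0$. The function $u-u_*$ tends to $+\infty$ at $\Sigma$ and has positive outer normal derivative. It therefore attains its minimum at a point of $\Omega\setminus\Sigma$. As $\log|z_1|$ is pluriharmonic there, at that point
\[
\sigma_k(\lambda(u_{i\bar j}))\ge(2n)^{-k}\min_{\bar\Omega}\sigma_k\big(\lambda((\rho_0)_{i\bar j})\big)>0 .
\]
Any positive constant $\psi$ smaller than this lower bound has the required property. \qed

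\end{document}
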